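\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{D_{\mathrm{KL}}}
\newcommand{\lc}{\lambda_{\mathrm c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\bh}{\mathbf h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
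\newcommand{\para}[1]{\smallskip\noindent\textbf{#1}\ }

\title[The sharp mixing exponent across the phase transition]{The Sharp Mixing Exponent Across the\\ Hard-Core Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How slow can Glauber dynamics be just above the uniqueness threshold?
For the hard-core model on $n$-vertex graphs of maximum degree $d$ at fugacity $(1+\delta)\lc(d)$, Ju, Liu, and Yin showed that the worst-case mixing time is $\exp\{\Theta(n\delta^2/d)\}n^{1+\Theta(1)}$.
We determine both implicit constants. For every fixed $d\ge3$ and every sequence $0\le\delta=\delta(n)\to0$, the worst-case mixing time is
\[
 n^{3/2+o(1)}\exp\left\{\left(\frac{3(d-2)}{4d^2}+o(1)\right)n\delta^2\right\}.
\]
Thus, to leading order, no graph has a higher barrier than a random regular bipartite graph.
The proof reveals vacant vertices $d-1$ times faster than occupied ones. At this ratio, the revealed vertices damp influences along self-avoiding walks at an explicit rate, whatever the hidden configuration is.
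\end{abstract}
\maketitle

\section{Introduction}

Which graphs slow down local sampling the most at the onset of a phase transition, and by how much? We answer this question for the hard-core model, which gives an independent set $I$ of a graph $G$ the probability $\mu_{G,\lambda}(I)=\lambda^{|I|}/Z_G(\lambda)$. We write $X\in\{0,1\}^{V(G)}$ for the indicator vector of $I$. One step of \emph{Glauber dynamics} resamples a uniformly random coordinate of $X$ given the others. Let $\tmix$ be its worst-start mixing time at total-variation distance $1/4$, and let $\trel$ be its relaxation time.

On graphs of maximum degree $d\ge3$, the behavior of this chain changes at the tree-uniqueness threshold
\[
 \lc=\lc(d)=\frac{(d-1)^{d-1}}{(d-2)^d}.
\]
For fixed $\lambda<\lc$, it mixes in $O(n\log n)$ steps on $n$ vertices \cite{CLV}. At $\lc$ it still mixes in polynomial time \cite{CCYZ,CJ}. Ju, Liu, and Yin \cite{JLY} recently described the passage to exponential time. At $\lambda=(1+\delta)\lc$ with small $\delta\ge0$ and fixed $d$, their Theorems 1.4 and 2.4 give
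\begin{equation}\label{eq:old}
 \Omega\bigl(n^{3/2}\bigr)\,e^{cn\delta^2/d}\le\max_G\tmix\le
 O\bigl(n^{2+1/(d-2)}\log^2n\bigr)\,e^{Cn\delta^2/d},
\end{equation}
with unspecified constants $0<c<C$. When $n\delta^2\gg\log n$, the two sides agree only up to a fixed power. When $n\delta^2=O(\log n)$, they leave the degree of the polynomial open. We close both gaps.

\subsection{Main results}

Put
\[
 \kappa_d=\frac{3(d-2)}{4d^2}.
\]

\begin{theorem}[Sharp near-critical upper bound]\label{thm:upper}
For every $d\ge3$ and $\eps>0$ there are $C,\delta_0>0$ such that, for every $n$-vertex graph of maximum degree at most $d$ and every $0\le\delta\le\delta_0$, Glauber dynamics at fugacity $(1+\delta)\lc(d)$ satisfies
\[
 \tmix\le Cn^{3/2+\eps}\exp\{(\kappa_d+\eps)n\delta^2\}.
\]
\end{theorem}

The quantity $\kappa_dn\delta^2$ is the leading term of the free-energy barrier of the random symmetric bipartite graph analyzed in \cite[Theorem 6.15]{JLY}. That example shows that neither $\kappa_d$ nor $3/2$ can be lowered.

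\begin{theorem}[Mixing-time transition with sharp exponents]\label{thm:sharp}
Fix $d\ge3$ and let $0\le\delta_n\to0$. At fugacity $(1+\delta_n)\lc(d)$,
\[
 \log\max_G\tmix=(1+o(1))\left(\frac32\log n+\frac{3(d-2)}{4d^2}\,n\delta_n^2\right),
\]
where $G$ ranges over $n$-vertex graphs of maximum degree at most $d$. The same holds for $\trel$.
\end{theorem}

For example, the worst-case mixing time is $n^{3/2+\kappa_da^2+o(1)}$ at $\delta_n=a\sqrt{(\log n)/n}$. It is $\exp\{(\kappa_d+o(1))n^{1-2a}\}$ at $\delta_n=n^{-a}$ with $0<a<1/2$. Theorem~\ref{thm:upper} applies to all induced subgraphs, so self-reducibility \cite{JVV} also gives a randomized approximation of $Z_G(\lambda)$, at fixed accuracy, in time $e^{(\kappa_d+\eps)n\delta^2}\operatorname{poly}(n)$.

\begin{remark}[Scope]
The degree is fixed here, whereas the upper bound of \cite{JLY} is uniform in $d$. We do not quantify the $o(1)$ terms. For fixed $\delta$, we determine the exponential rate only up to a relative error that vanishes with $\delta$.
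\end{remark}

\subsection{Related work}

\para{Mixing at and above uniqueness.}
The bounds of \cite{CCYZ,CJ,JLY} integrate a covariance estimate along field dynamics \cite{CFYZ,CE}, and that estimate holds for the \emph{worst} pinning. Related arguments treat other antiferromagnetic two-spin systems at the threshold \cite{CJMYZ} and the near-critical ferromagnetic Ising model \cite{Pei}. We use the marginal response bound of \cite{JLY} as an a priori estimate and sharpen it for \emph{typical} pinnings. For the Curie--Weiss model at inverse temperature $1+\delta$, the analogous exponent $(3/4+o(1))n\delta^2$ is due to Ding, Lubetzky, and Peres \cite{DLP}.

\para{Localization and mixtures.}
Our pinning process is a localization scheme in the sense of Chen and Eldan \cite{CE}. We use their method of deriving entropy bounds from covariance bounds under tilts. Covariance control along typical localization paths goes back to Eldan \cite{Eld}. The overlap argument in Section~\ref{sec:var} adapts the comparison of $\chi^2$-contraction with Dobrushin's coefficient \cite{CIR} and uses the Hellinger process \cite{JS}. Pairwise comparison of mixture components also appears in \cite{BGMZ}.

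\para{Self-avoiding walks.}
We work on Weitz's tree \cite{Wei} with the square-root weights of \cite{LLY,SSSY}. The counting algorithm of \cite[Section 5.3]{JLY} already uses the fact that random revelation suppresses long walks. Here we need the exact rate of suppression, including the effect of pins that lie off the walk. For the polynomial factor only, we also use the birthday bound for non-backtracking walks of Bencs, Goldberg, Jenssen, Jerrum, Pete, Regts, and Yin \cite{BGJ}; see also Dozier \cite{Doz}.

\section{Proof outline}\label{sec:outline}

This section states the key estimates and deduces the main theorems from them. Fix $d\ge3$ and put $D=d-1$. Three constants recur:
\begin{equation}\label{eq:const}
 g=\frac{D-1}{2D},\qquad k=\frac{d^2}{2D},\qquad \gamma=\frac{d(D-1)}{48D^2}.
 \qquad\text{They satisfy}\quad k-(D-1)g=2,\quad \frac{g^2}{16d\gamma}=\kappa_d.
\end{equation}
Per level of the tree recursion, $g$ measures the growth of influences caused by excess fugacity, $k$ their damping by pins, and $\gamma$ their cubic saturation.

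Let $\mu$ be the hard-core law on $G$ at fugacity $\lc e^t$, where $t=\log(1+\delta)$. We argue along a sequence of instances with two auxiliary scales $\sigma$ and $s_1$ such that
\begin{equation}\label{eq:regime}
 0\le t\le\sigma\le s_1\to0,\qquad n\sigma^2\to\infty.
\end{equation}
All lemmas and propositions that involve these scales are asserted for large $n$, uniformly in times, pinnings, fields, and test functions. Constants $c,C$ depend only on $d$ unless a subscript is shown. The symbols $O(\cdot)$ and $o(\cdot)$ may depend on any fixed parameter.

\subsection{A balanced pinning process}

Draw $X\sim\mu$. Given $X$, reveal the vertices independently as follows. An occupied vertex is revealed at rate $1$. A vacant vertex is revealed at rate $D$ until time $s_1$, and never afterwards. Let $Y_s$ be the partial configuration, or \emph{pinning}, seen by time $s$. Its \emph{residual graph} $H_s$ is obtained by deleting the pinned vertices and the neighbors of occupied pins. By Bayes' rule, the law $\mu_s$ of $X$ given the history is the hard-core law on $H_s$ at fugacity $\lc e^{\tau_s}$, where
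\[
 \tau_s=t+Db-s,\qquad b=b(s)=\min\{s,s_1\}.
\]
Since $s\ge b$, \eqref{eq:const} gives
\begin{equation}\label{eq:net}
 g\tau_s-kb\le gt-2b.
\end{equation}

The fugacity initially \emph{increases}, but the pins more than compensate. Seen from the root of a tree, an occupied pin deletes its parent, and so it damps influences $D$ times as much as a vacant pin. Our rates therefore equalize the expected damping of the two spins. This lets us prove estimates conditionally on each value of $X$, which is what an arbitrary test function requires.

\subsection{Response and covariance after pinning}

For a hard-core law $\nu$ with marginals $p_v$, let $\nu^{\bh}\propto e^{\langle\bh,X\rangle}\nu$, and define
\[
 J_v=\frac1{p_v}+\frac D{1-p_v},\qquad
 \rho_v(h)=\max_{\|\bh\|_\infty,\|\bh'\|_\infty\le h}\bigl|\nu^{\bh}(X_v=1)-\nu^{\bh'}(X_v=1)\bigr|.
\]
Write $J=\operatorname{diag}(J_v)$, and put
\[
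 \cR(s)=\frac{(gt-2b(s))_+}{4d\gamma},\qquad\text{so that}\qquad \int_0^{2d\sigma}\cR(s)\,ds=\kappa_dt^2 .
\]

\begin{lemma}[Mean-square response]\label{lem:response}
For every $\eps>0$ there is $\eta>0$ with the following property. For each $s\le2d\sigma$ there is an event $\cG_s$, determined by $Y_s$, with $\Pp(\cG_s^c\mid X)\le e^{-\eta n\sigma}$ for every value of $X$. On $\cG_s$, let $H$ be the residual graph of any pinning that extends $Y_s$ by at most $\eta n\sigma$ pins, and let $|\tau-\tau_s|\le\eta\sigma$. Then the hard-core law on $H$ at fugacity $\lc e^\tau$ satisfies
\[
 \frac18\sum_vJ_v\,\rho_v(\eta\sigma^{3/2})^2\le n\bigl(\cR(s)+\eps\sigma\bigr).
\]
\end{lemma}

\begin{lemma}[Covariance]\label{lem:cov}
Let $J$ be the matrix associated with $\mu_s$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Fix $0<\eps<1/2$ and $K>0$, and let $s_1=n^{-\eps}$. There is $\eta>0$ such that, for $2d\sigma\le s\le2ds_1$ and given any value of $X$, with probability at least $1-n^{-K}$,
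\[
 \Cov_{\mu_s^{\bh}}(X)\preceq\frac{2+\eps}{2b-gt}\,J^{-1}\qquad\text{for all }\|\bh\|_\infty\le\eta b.
\]
\item There is $s_2=s_2(d)>0$ such that $\Cov_{\mu_s^{\bh}}(X)\preceq(C/s)J^{-1}$ whenever $2ds_1\le s\le s_2$ and $\|\bh\|_\infty\le s/4$.
\end{enumerate}
\end{lemma}

\subsection{Variance and entropy along the process}

For a function $f$ of $X$, write
\[
 \cV(s)=\E\Var_{\mu_s}f,\qquad \cH(s)=\E\Ent_{\mu_s}f\quad(f\ge0),\qquad
 \cE(f)=\sum_v\E_\mu\Var(f\mid X_{-v}).
\]
Thus $\cE/n$ is the Dirichlet form of Glauber dynamics. The next estimate carries the whole exponential factor. Its proof bounds the probability that the pins fail to distinguish two level sets of $f$. The factor $1/8$ in Lemma~\ref{lem:response} comes from the Hellinger distance between the corresponding revelation rates.

\begin{proposition}[Sharp variance loss]\label{prop:var}
For every $f$, we have $\cV(2d\sigma)\ge\exp\{-\kappa_dnt^2-o(n\sigma^2)\}\,\cV(0)$.
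\end{proposition}

\begin{proposition}[Entropy loss]\label{prop:ent}
For every $f\ge0$:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\cH(0)\le2\cH(2d\sigma)+Cn\sigma^2\,\E_\mu f$.
\item If $s_1=n^{-\eps}$, with $0<\eps<1/2$ and $K>0$ fixed, then
$\cH(2d\sigma)\le C(s_1/\sigma)^{1+\eps}\cH(2ds_1)+n^{-K}\cH(0)$.
\item $\cH(2ds_1)\le s_1^{-C}\cE(\sqrt f)$.
\end{enumerate}
\end{proposition}

Applying (ii) and (iii) to $1+zf$ and letting $z\to0$ gives the same two inequalities with $\cV$ in place of $\cH$ and $\cE(f)$ in place of $\cE(\sqrt f)$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
If the theorem fails for some $\eps$, there is a sequence of instances with $\delta\to0$ along which the ratio of $\tmix$ to $n^{3/2+\eps}e^{(\kappa_d+\eps)n\delta^2}$ diverges. This forces $n\to\infty$. After passing to a subsequence, one of two cases holds.

Suppose first that $nt^2/\log n\to\infty$. Take $\sigma=s_1=t$. Proposition~\ref{prop:var} and the variance form of Proposition~\ref{prop:ent}(iii) give $\trel\le nt^{-C}e^{(\kappa_d+o(1))nt^2}$. Every state has probability at least $e^{-Cn}$, so $\tmix\le Cn\,\trel\le e^{(\kappa_d+o(1))nt^2}$. This is a contradiction.

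Suppose next that $nt^2\le A\log n$ for a fixed $A\ge1$. Take $\sigma=\sqrt{A(\log n)/n}$ and $s_1=n^{-\eps'}$ with $\eps'$ small and fixed, and take $K=\kappa_dA+1$. Proposition~\ref{prop:var} and the variance forms of (ii) and (iii) give
\[
 n^{-o(1)}e^{-\kappa_dnt^2}\Var_\mu f\le n^{1/2+C\eps'}\cE(f)+n^{-K}\Var_\mu f .
\]
The last term can be absorbed on the left. The three parts of Proposition~\ref{prop:ent} also give
\[
 \Ent_\mu f^2\le n^{1/2+C\eps'}\cE(f)+CA\log n\;\E_\mu f^2 .
\]
Apply this to $\bar f=f-\E_\mu f$ and use Rothaus's inequality $\Ent f^2\le\Ent\bar f^2+2\Var f$ \cite{Rot}. We obtain
\[
 \Ent_\mu f^2\le B\,\cE(f),\qquad B=n^{1/2+C\eps'}e^{\kappa_dnt^2}.
\]
Since $\Var\sqrt f\le\Ent f$, entropy tensorizes approximately with constant $B$. Each Glauber step therefore contracts relative entropy by a factor $1-1/(nB)$, and Pinsker's inequality gives $\tmix\le CnB\log n$. For small $\eps'$ this is again a contradiction.
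\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Recall that $\tmix\ge(\trel-1)\log2$ \cite[Theorem 12.5]{LP}. Theorem~\ref{thm:upper} thus bounds both quantities from above. For the lower bound, apply \ref{F:lower} below on $4\lfloor n/4\rfloor$ vertices and add isolated vertices, which cannot decrease $\trel$. Finally, $t=(1+o(1))\delta_n$ and $\log(1+nt^2)=o(\log n+nt^2)$.
\end{proof}

\para{Organization of the remaining proofs.}
Section~\ref{sec:prelim} collects known results. Sections~\ref{sec:ent} and~\ref{sec:var} derive Propositions~\ref{prop:ent} and~\ref{prop:var} from Lemmas~\ref{lem:response} and~\ref{lem:cov}. Section~\ref{sec:tree} reduces those lemmas to a damping estimate, which is proved in Section~\ref{sec:damp}.

\section{Preliminaries}\label{sec:prelim}

All graphs have maximum degree at most $d$. When all fugacities lie in $[\lc/e,e\lc]$, every marginal lies in $[c,1-c]$, and hence $1\le J_v\le C$.

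\para{The tree recursion.}
If $w$ has neighbors $w_1,\dots,w_j$ in $H$, its occupation odds satisfy
\[
 R_H(w)=\lambda_w\prod_{i}\bigl(1+R_{H-\{w,w_1,\dots,w_{i-1}\}}(w_i)\bigr)^{-1}.
\]
Unfolding this identity from a vertex $v$ produces Weitz's tree \cite{Wei}. Its nodes are self-avoiding paths from $v$, and the value at a node is the marginal of its endpoint in an induced subgraph of $H$. A self-avoiding one-step extension of a node is again a node if the new vertex has no neighbor on the path except its predecessor. For a directed edge $e=(v,w)$, let $T_e$ be the subtree rooted at the path $e$. The \emph{depth} $|u|$ of a path $u$ is its number of edges minus one, so $|e|=0$.

We consider solutions of the recursion with node-dependent fugacities,
\begin{equation}\label{eq:rec}
 \frac{x_u}{1-x_u}=\lc e^{\tau_u}\prod_{i\text{ child of }u}(1-x_i).
\end{equation}
At $\lc$, the $D$-ary recursion has fixed point $1/D$. A root with $d$ children of value $1/D$ has marginal $1/d$, which corresponds to $J_v=2d$.

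\para{Results used from the literature.}
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F:unique} \emph{Uniqueness at $\lc$} \cite{Kel,Wei}. The root value of the complete $D$-ary tree of depth $R$ at fugacity $\lc$ tends to $1/D$ as $R\to\infty$, uniformly in the leaf values. By continuity, for every $\xi>0$ there are $R,\tau_0$ such that \eqref{eq:rec}, with all $|\tau_{u'}|\le\tau_0$, implies $|x_u-1/D|\le\xi$ whenever the subtree at $u$ is complete $D$-ary to depth $R$.
\item\label{F:resp} \emph{Marginal response} \cite[Lemma 2.2]{JLY}. On any graph at fugacity $\lc e^\tau$ with $\tau\le2^{-18}$, we have $\rho_v(h)\le C(\sqrt{\tau_+}+h^{1/3})$ for all $v$ and $0<h\le2^{-27}$.
\item\label{F:clv} \emph{Subcritical tensorization} \cite{CLV}. For fugacities in a compact subset of $(0,\lc)$, the hard-core law $\nu$ satisfies $\Ent_\nu f\le C'\sum_v\E_\nu\Ent(f\mid X_{-v})$, where $C'$ depends only on $d$ and that subset.
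\item\label{F:bday} \emph{Birthday bound} \cite{BGJ}. On a $d$-regular graph with $N$ vertices, the non-backtracking random walk from any vertex first repeats a vertex after at most $C\sqrt N\log N$ steps in expectation.
\item\label{F:lower} \emph{Lower bound} \cite[Theorem 6.15]{JLY}. For all large $n$ divisible by four and all $0\le t\le c$, some $d$-regular bipartite graph on $n$ vertices at fugacity $\lc e^t$ has
$\trel\ge cn^{3/2}(1+nt^2)^{-1/2}\exp\{n(\kappa_dt^2-Ct^3)\}$.
\end{enumerate}

\section{Entropy along the pinning process}\label{sec:ent}

\subsection{Marginals of laws with small relative entropy}

For a law $\alpha$ on configurations, write $\alpha_v=\alpha(X_v=1)$. Part (a) below uses the symmetrization from the proof of \cite[Lemma 2.3]{JLY}.

\begin{lemma}\label{lem:transport}
Let $\nu$ be a hard-core law at fugacity $\lc e^\tau$ with marginals $p_v$, and let $\alpha,\beta\ll\nu$.
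\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For $h>0$, $\ \sum_v(|\alpha_v-\beta_v|-\rho_v(h))_+\le\bigl(\KL(\alpha\|\nu)+\KL(\beta\|\nu)\bigr)/h$.
\item If $C\sqrt{|\tau|}<r\le1$ and $j\in\{2,3\}$, then $\sum_{v:|\alpha_v-p_v|>r}|\alpha_v-p_v|^j\le Cr^{j-4}\KL(\alpha\|\nu)$.
\item If $\Cov_{\nu^{\bh}}(X)\preceq\chi J^{-1}$ for all $\|\bh\|_\infty\le r\max_vJ_v/\chi$, then
$\sum_{v:|\alpha_v-p_v|\le r}J_v(\alpha_v-p_v)^2\le2\chi\KL(\alpha\|\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Psi(\bh)=\log\E_\nu e^{\langle\bh,X\rangle}$. The variational formula for relative entropy gives $\sum_v\bh_v\alpha_v\le\KL(\alpha\|\nu)+\Psi(\bh)$.

For (a), let $z_v$ be the sign of $\alpha_v-\beta_v$ if $|\alpha_v-\beta_v|>\rho_v(h)$, and $0$ otherwise. Apply the formula to $(\alpha,hz)$ and to $(\beta,-hz)$, and add. Differentiation in $h$ shows that $\Psi(hz)+\Psi(-hz)\le h\sum_v|z_v|\rho_v(h)$, which gives (a).

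For (b), take $\beta=\nu$ and $h=cr^3$, so that $\rho_v(h)\le r/2$ by \ref{F:resp}. By (a), at most $Cr^{-4}\KL(\alpha\|\nu)$ vertices have $|\alpha_v-p_v|>r$. Sum this estimate over the thresholds $r,2r,4r,\dots$.

For (c), take $\bh_v=J_v(\alpha_v-p_v)\one\{|\alpha_v-p_v|\le r\}/\chi$. Taylor's formula gives $\Psi(\bh)\le\sum_v\bh_vp_v+\frac\chi2\sum_v\bh_v^2/J_v$, and (c) follows.
\end{proof}

\subsection{The rate of entropy loss}

\begin{proof}[Proof of Proposition~\ref{prop:ent}]
Normalize $\E_\mu f=1$, and run the pinning process with $X\sim f\mu$. Write $\E_f$ for the corresponding expectation and $\alpha\propto f\mu_s$ for the conditional law of $X$ at time $s$. Then $\cH(s)=\E_f\KL(\alpha\|\mu_s)$. By the chain rule, $\cH(0)-\cH(s)$ is the relative entropy between the laws of the history under $f\mu$ and under $\mu$.

Under $f\mu$, a vertex of $H_s$ is revealed occupied at rate $\alpha_v$ and vacant at rate $D\one_{s<s_1}(1-\alpha_v)$. Under $\mu$, replace $\alpha_v$ by $p_v$. All other vertices have the same rates under both laws. With $\phi(a,p)=a\log(a/p)-a+p$, the entropy formula for jump processes gives $-\cH'(s)=\E_fI_s$, where
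\begin{equation}\label{eq:I}
 I_s=\sum_v\bigl[\phi(\alpha_v,p_v)+D\one_{s<s_1}\phi(1-\alpha_v,1-p_v)\bigr]
 \le\sum_v\Bigl[\tfrac12J_v(\alpha_v-p_v)^2+C|\alpha_v-p_v|^3\Bigr].
\end{equation}

\para{Part (i).}
For $s\le2d\sigma$ we have $|\tau_s|\le C\sigma$. Lemma~\ref{lem:transport}(b) gives $I_s\le Cnr^2+Cr^{-2}\KL(\alpha\|\mu_s)$. Taking $r^2$ to be a large multiple of $\sigma$ yields
\begin{equation}\label{eq:crude}
 I_s\le Cn\sigma+\frac{\KL(\alpha\|\mu_s)}{4d\sigma}.
\end{equation}
Integrate over $[0,2d\sigma]$ and use $\cH(s)\le\cH(0)$.

\para{Part (ii).}
Apply Lemma~\ref{lem:cov}(i) with $K+3$ in place of $K$, and fix $r>0$ small in terms of $\eps$ and $\eta$. When the covariance bound holds, \eqref{eq:I} and Lemma~\ref{lem:transport}(b),(c) give
\[
 I_s\le\Bigl[(1+Cr)\frac{2+\eps}{2b-gt}+Cr^{-2}\Bigr]\KL(\alpha\|\mu_s)\le\frac{1+\eps}{b-gt/2}\KL(\alpha\|\mu_s).
\]
On the failure event $\mathcal B$, Pinsker's inequality gives $I_s\le Cn\KL(\alpha\|\mu_s)$. Moreover, $\Ent_{\mu_s}f\le\E_{\mu_s}\phi(f,1)$ and $\phi\ge0$. Conditioning on $X$ therefore gives
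\[
 \E_f[\KL(\alpha\|\mu_s)\one_{\mathcal B}]=\E[\one_{\mathcal B}\Ent_{\mu_s}f]\le\E[\phi(f(X),1)\one_{\mathcal B}]\le n^{-K-3}\cH(0).
\]
Hence $-\cH'\le\frac{1+\eps}{b-gt/2}\cH+Cn^{-K-2}\cH(0)$. Since $\int_{2d\sigma}^{2ds_1}(b-gt/2)^{-1}ds\le\log(s_1/\sigma)+C$ and $s_1/\sigma\le\sqrt n$, Gr\"onwall's inequality proves (ii).

\para{Part (iii).}
On $[2ds_1,s_2]$, use Lemma~\ref{lem:cov}(ii) and Lemma~\ref{lem:transport}(c) with $r=1$ and $\chi$ a large multiple of $1/s$. This gives $-\cH'\le(C/s)\cH$, and so $\cH(2ds_1)\le s_1^{-C}\cH(s_2)$. At time $s_2$ we have $-s_2\le\tau_{s_2}\le-s_2/2$. By \ref{F:clv} and the two-point log-Sobolev inequality,
\[
 \cH(s_2)\le C\sum_v\E\Var(\sqrt f\mid X_{-v},Y_{s_2})\le C\cE(\sqrt f).\qedhere
\]
\end{proof}

\section{The sharp rate of variance loss}\label{sec:var}

Fix $0<\eps<1$, and take $\eta$ and $\cG_s$ from Lemma~\ref{lem:response}. Divide $[0,2d\sigma]$ into equal steps of length $\vartheta=\Lambda/(n\sigma)$, where $\Lambda\in[\Lambda_0,2\Lambda_0]$ and the constant $\Lambda_0$ is large in terms of $d$ and $\eps$. In the next two lemmas we consider one step $[s,s+\vartheta]$ and condition on a value of $Y_s$ in $\cG_s$. Let $P$ be the law of the history during this step, and let $P_A$ be its law given $X\in A$.

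\subsection{Two events are hard to tell apart}

\begin{lemma}[Overlap]\label{lem:overlap}
Fix $p_0>0$. If $\mu_s(A),\mu_s(B)\ge p_0$, then
\[
 \int\min\{dP_A,dP_B\}\ge\omega:=\tfrac12\exp\{-n\vartheta\cR(s)-3\eps\Lambda\}.
\]
\end{lemma}

\begin{proof}
At a time $s'$ in the step, put $\alpha=\mu_{s'}(\cdot\mid A)$ and $\beta=\mu_{s'}(\cdot\mid B)$. These laws determine the revelation rates under $P_A$ and $P_B$, as in Section~\ref{sec:ent}. Let $p_v$ be the marginals of $\mu_{s'}$, and put $a_v=|\alpha_v-p_v|+|\beta_v-p_v|$. Fix a constant $c_0>0$ with $2c_0\le p_v\le1-2c_0$ on $H_{s'}$.

Define a third law $Q$ on histories. Its rates are the geometric means of the rates under $P_A$ and $P_B$, except that a vertex with $a_v>c_0$ has rate zero. Let $\Theta$ be the time integral of the average total rate under $P_A$ and $P_B$, minus the total rate under $Q$. Let $Z=\log(dP_A/dP_B)$ be the running log-likelihood ratio. On the support of $Q$, the density formula for jump processes gives
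\begin{equation}\label{eq:hell}
 \min\{dP_A,dP_B\}=e^{-\Theta-|Z|/2}\,dQ .
\end{equation}
For rates $x,y$ bounded above and away from zero,
\[
 \frac{x+y}2-\sqrt{xy}=\frac{(x-y)^2}{8x}+O(|x-y|^3),\qquad \sqrt{xy}\log\frac xy-(x-y)=O(|x-y|^3).
\]
A vertex with $a_v>c_0$ contributes at most $Ca_v^3$ to each of the rates estimated next. Hence
\[
 \Theta'\le\frac18\sum_vJ_v(\alpha_v-\beta_v)^2+C\sum_va_v^3 .
\]
Under $Q$, the drift of $Z$ is at most $C\sum_va_v^3$ in absolute value, and its predictable quadratic variation grows at rate at most $C\sum_va_v^2$.

Stop the process as soon as one of the following occurs:
\begin{enumerate}[label=(\arabic*)]
\item $\Theta\ge n\vartheta\cR(s)+2\eps\Lambda$;
\item $|Z|>\eps\Lambda$;
\item $dP/dQ>10$;
\item more than $\eta n\sigma$ new pins have appeared.
\end{enumerate}
Before stopping, \eqref{eq:hell} gives $\mu_{s'}(A)=\mu_s(A)\,dP_A/dP\ge p_0e^{-C\Lambda}/10$, and likewise for $B$. Thus $\alpha$ and $\beta$ have relative entropy $O(1)$ with respect to $\mu_{s'}$. Apply Lemma~\ref{lem:transport}(b) with $r=C\sqrt\sigma$, and recall that $1/\sigma=o(n\sigma)$. We get
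\[
 \sum_va_v^2\le Cn\sigma,\qquad \sum_va_v^3=o(n\sigma).
\]
By the same lemma, the vertices with $\max\{|\alpha_v-p_v|,|\beta_v-p_v|\}>r$ contribute $O(1/\sigma)$ to $\sum_v(\alpha_v-\beta_v)^2$. Every other vertex satisfies
$(\alpha_v-\beta_v)^2\le\rho_v(h)^2+4r(|\alpha_v-\beta_v|-\rho_v(h))_+$.
With $h=\eta\sigma^{3/2}$, the last terms sum to $O(r/h)=O(1/\sigma)$ by Lemma~\ref{lem:transport}(a). Since $|\tau_{s'}-\tau_s|\le D\vartheta\le\eta\sigma$, Lemma~\ref{lem:response} now yields
\[
 \Theta'\le n\cR(s)+\eps n\sigma+o(n\sigma).
\]

So (1) never causes the stop. Up to the stopping time, $Z$ has total drift $o(1)$ and predictable quadratic variation at most $C\Lambda$. Hence (2) causes the stop with $Q$-probability at most $C/(\eps^2\Lambda)\le1/10$. The ratio $dP/dQ$ is a nonnegative $Q$-supermartingale, so (3) has probability at most $1/10$. The expected number of new pins is at most $dn\vartheta=o(n\sigma)$, so (4) has probability $o(1)$. With $Q$-probability at least $1/2$ there is no stop. Integrate \eqref{eq:hell} over this event.
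\end{proof}

\subsection{From overlap to variance}

Cheeger's inequality would double the exponent in Lemma~\ref{lem:overlap}. We use it only on small sets, where the expansion is constant, and compare the remaining level sets in pairs.

\begin{lemma}[One step]\label{lem:step}
For every $f$,
\[
 \cD(f):=\E[\Var_{\mu_{s+\vartheta}}f\mid Y_s]\ge\exp\{-n\vartheta\cR(s)-4\eps\Lambda\}\Var_{\mu_s}f .
\]
\end{lemma}

\begin{proof}
The functional $\cD$ is the Dirichlet form of the $\mu_s$-reversible chain that runs the pinning process for one step and then resamples $X$ given the pins. Therefore $\sqrt{\cD}$ is a seminorm bounded by the $L^2(\mu_s)$ norm, and $\cD$ does not increase under $1$-Lipschitz maps.

\para{Small sets.}
We claim that $\cD(\one_A)\ge\mu_s(A)/4$ whenever $0<\mu_s(A)\le T^{-2}$, where $T$ is a large constant depending on $\Lambda_0$. Integrating \eqref{eq:crude} over the step, with $\alpha=\mu_{s'}(\cdot\mid A)$, gives
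\[
 \E_{P_A}\log\frac{\mu_{s+\vartheta}(A)}{\mu_s(A)}\le C\Lambda+o(1)\log\frac1{\mu_s(A)} .
\]
The negative part of the logarithm has mean at most $1$, because $\E_{P_A}[\mu_s(A)/\mu_{s+\vartheta}(A)]\le1$. For large $T$, Markov's inequality gives $P_A(\mu_{s+\vartheta}(A)\ge1/2)\le1/2$. Since $\cD(\one_A)=\mu_s(A)\E_{P_A}[1-\mu_{s+\vartheta}(A)]$, the claim follows.

Normalize $f$ to have mean $0$ and variance $1$. Let $f_1$ be $f$ clipped to $[-T,T]$, and let $f_2=|f-f_1|$. The support of $f_2$ has measure at most $T^{-2}$. By the claim and the Dirichlet version of Cheeger's inequality \cite[Chapter 13]{LP}, $\cD(f)\ge\cD(f_2)\ge\|f_2\|_2^2/32$. If $\|f_2\|_2\ge1/2$, we obtain $\cD(f)\ge1/128$, which suffices. Otherwise $\Var f_1\ge1/4$.

\para{Bounded functions.}
Given $\xi>0$, round $f_1$ to a fine grid and merge the level sets of very small measure into the heaviest one. This produces $\tilde f$ with $\|\tilde f-f_1\|_2\le\xi$, whose level sets $A_i$ have measures $w_i\ge p_0(T,\xi)>0$. Let $z_i$ be its value on $A_i$, and put $M=\E_{\mu_{s+\vartheta}}\tilde f$. By Lemma~\ref{lem:overlap},
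\[
 \cD(\tilde f)=\frac12\sum_{i,j}w_iw_j\Bigl[\int(z_i-M)^2dP_{A_i}+\int(z_j-M)^2dP_{A_j}\Bigr]
 \ge\frac\omega4\sum_{i,j}w_iw_j(z_i-z_j)^2=\frac\omega2\Var\tilde f .
\]
Since $\omega\ge e^{-C\Lambda_0}$, a sufficiently small constant $\xi$ gives
$\sqrt{\cD(f)}\ge\sqrt{\omega/2}\,(1/2-\xi)-\xi\ge\sqrt\omega/4$. This proves the lemma once $e^{\eps\Lambda_0}\ge128$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:var}]
The failure probability of $\cG_s$ is small for every value of $X$, so
\[
 \E[\one_{\cG_s^c}\Var_{\mu_s}f]\le\E[\one_{\cG_s^c}(f(X)-\E_\mu f)^2]\le e^{-\eta n\sigma}\cV(0).
\]
Lemma~\ref{lem:step} therefore gives $\cV(s+\vartheta)\ge e^{-n\vartheta\cR(s)-4\eps\Lambda}\cV(s)-e^{-\eta n\sigma}\cV(0)$. There are $2dn\sigma^2/\Lambda$ steps. As $\cR$ is nonincreasing, the terms $n\vartheta\cR(s)$ sum to at most $\kappa_dnt^2+O(1)$. Hence
\[
 \cV(2d\sigma)\ge\bigl[e^{-\kappa_dnt^2-8d\eps n\sigma^2-O(1)}-2dn\sigma^2e^{-\eta n\sigma}\bigr]\cV(0).
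\]
The second term is negligible because $\sigma\to0$, and $\eps$ is arbitrary.
\end{proof}

\section{Response and covariance on the self-avoiding-walk tree}\label{sec:tree}

\subsection{Weights and walks}

Put $\psi_\tau(x)=\lambda(1-x)^D/(1+\lambda(1-x)^D)$ with $\lambda=\lc e^\tau$, and define $\Phi$ by
\[
 e^{2\Phi(\tau)}=\max_{0\le x\le1}D^2x\,\psi_\tau(x).
\]
The logarithmic derivative in $x$ is $1/x-D(1-\psi_\tau(x))/(1-x)$. It has negative derivative, and for $\tau=0$ it vanishes at $x=1/D$. Hence $\Phi(0)=0$, and the envelope theorem gives $\Phi(\tau)=g\tau+O(\tau^2)$.

For a solution of \eqref{eq:rec} on $T_e$, give a child $i$ of $u$ the weight $\pi_i=e^{-\Phi(\tau_u)}\sqrt{x_ux_i}$. By AM--GM, $x_u\le\psi_{\tau_u}(\sum_ix_i/D)$, so
\begin{equation}\label{eq:l2}
 \sum_{i\text{ child of }u}\pi_i^2\le\frac1D,\qquad\text{and in particular}\qquad\sum_{i\text{ child of }u}\pi_i\le1 .
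\end{equation}
Let $\Pi(u)$ be the product of the weights from $e$ down to $u$. Call a solution \emph{admissible} if all $|\tau_u|\le\sqrt{s_1}$, and define
\[
 W_\ell(e)=\sup_{\text{admissible}}\ \sum_{u\in T_e,\,|u|=\ell}\Pi(u).
\]
This is nonincreasing in $\ell$. Set $W_\ell(e)=0$ when $e$ is not an edge of the residual graph. For vectors indexed by directed edges, write $\|z\|^2=\frac1{dn}\sum_ez_e^2$.

\begin{proposition}[Damping]\label{prop:damp}
Condition on any value of $X$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For fixed $K,\xi>0$ there is $\eta>0$ such that, for $s\le2d\sigma$, the following holds with probability at least $1-e^{-\eta n\sigma}$. For every extension of $Y_s$ by at most $\eta n\sigma$ pins and every $\ell\le K/\sigma$, we have $\|W_\ell\|\le e^{-kb\ell}+\xi$.
\item Fix $\eps,K>0$ and $0<\zeta\le1/10$, and let $s_1=n^{-\eps}$. For $2d\sigma\le s\le2ds_1$, with probability at least $1-n^{-K}$, the graph $H_s$ satisfies $W_\ell(e)\le(1+\zeta)e^{-(k-4\zeta)b\ell}$ for all $e$ and $\ell$.
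\end{enumerate}
\end{proposition}

We also need to know that irregular parts of the tree carry little weight. The \emph{plain walk} in a graph moves from a path to each of its self-avoiding one-step extensions with probability $1/D$, and dies with the remaining probability. By \eqref{eq:l2} and Cauchy--Schwarz, every set $\mathcal A$ of depth-$\ell$ nodes satisfies
\begin{equation}\label{eq:cs}
 \Bigl(\sum_{u\in\mathcal A}\Pi(u)\Bigr)^2\le D^{-\ell}|\mathcal A|=\Pp(\text{the plain walk from $e$ visits }\mathcal A).
\end{equation}

Call a path $u$ \emph{$L$-open} if $|u|\ge L$ and its prefix $u^-$ of depth $|u|-L$ has $D^{5L}$ self-avoiding extensions by $5L$ steps. Its \emph{block} is the set of endpoints of the extensions of $u$ by $1,\dots,L$ steps. Call a vertex \emph{$L$-clean} if its radius-$L$ ball induces the radius-$L$ ball of the $d$-regular tree.

\begin{lemma}[Open paths]\label{lem:open}
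The following hold in any graph with at most $n$ vertices.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The endpoint of an $L$-open path $u$ is $L$-clean. Together with the block it induces a complete $D$-ary tree, and no other vertex of $u$ has a neighbor in the block.
\item Two $L$-open prefixes of one path have disjoint blocks if their depths differ by at least $L$.
\item The expected number of depths at which the plain walk is alive and not $L$-open is at most $C_L$.
\item If $\mathcal U$ is the set of directed edges starting at a vertex that is not $L$-clean, then $\|W_\ell\one_{\mathcal U}\|^2\le C_L/(\ell+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u$ is open, all non-backtracking extensions of $u^-$ by at most $5L$ steps are self-avoiding. Suppose two different extensions, by at most $2L+1$ and $2L$ steps, had the same endpoint. Follow the first until it rejoins the second, and return along the second to the point where they split. This is a non-backtracking extension by at most $4L+1$ steps that repeats a vertex, which is impossible. So the extensions of $u^-$ by at most $2L$ steps span an induced complete $D$-ary tree, and only its root has a neighbor earlier on $u^-$. This gives (a).

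For (b), suppose a vertex $w$ in the block of the longer prefix $u$ is within distance $L$ of a vertex of $u^-$. Walk from $u^-$ to $w$, which takes between $L+1$ and $2L$ steps, and continue to that vertex. After cancelling backtracks, we have a nonempty extension by at most $3L$ steps that is not self-avoiding.

For (c), a path with fewer than $D^{5L}$ self-avoiding extensions by $5L$ steps is followed by death within $5L$ steps with probability at least $D^{-5L}$. The number of such paths visited therefore has a geometric tail.

For (d), reversal maps a path starting in $\mathcal U$ to a path of the same depth that is not open. By (c), $\sum_{j\le\ell}\sum_{e\in\mathcal U}\Pp_e(\text{alive at depth }j)\le C_Ldn$. Survival probabilities decrease with $j$, so \eqref{eq:cs} proves (d).
\end{proof}

Combining \eqref{eq:cs}, part (c), and Cauchy--Schwarz over the depths gives
\begin{equation}\label{eq:nonopen}
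 \sum_{u\in T_e:\ |u|<\ell,\ u\text{ not $L$-open}}\Pi(u)\le C_L\sqrt\ell .
\end{equation}

\subsection{The mean-square response}

\begin{proof}[Proof of Lemma~\ref{lem:response}]
Choose in order a small $\eps_1$, a large $K$, a small $\xi$, a large $L$, and a small $\eta\le\xi$. Let $\cG_s$ be the event in Proposition~\ref{prop:damp}(i). The words open and clean refer to $L$ and to the graph $H$. Put $h=\eta\sigma^{3/2}$, and note that $|\tau|\le C\sigma$.

\para{A one-step inequality.}
Fix $v$ and two fields attaining $\rho_v(h)$. Let $y_u,y_u'$ be the two log odds at a node $u$ of the tree at $v$, and put $\Delta_u=|y_u-y_u'|$. Applying \ref{F:resp} to induced subgraphs gives $\Delta_u\le C\sqrt\sigma$. With $\varphi(y)=\log(1+e^y)$, define
\[
 x_u=\varphi'\Bigl(\frac{y_u+y_u'}2\Bigr),\qquad
 \Gamma_u=\sqrt{D/x_u}\,|\varphi(y_u)-\varphi(y_u')| .
\]
Taylor expansion about the midpoint gives
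\begin{equation}\label{eq:Gamma}
 \Gamma_u=\sqrt{Dx_u}\,\Delta_u\Bigl(1+\frac{(1-x_u)(1-2x_u)}{24}\Delta_u^2+O(\sigma^2)\Bigr).
\end{equation}
In logarithmic form, the recursion says that $y_u$ is the log fugacity at $u$ minus $\sum_i\varphi(y_i)$. Averaging the two recursions shows that $(x_u)$ solves \eqref{eq:rec} with
\[
 \tau_u=\tau-\frac1{8D}\sum_i(1-x_i)\Gamma_i^2+O(\sigma^{3/2}),
\]
so it is admissible. Subtracting them gives
\begin{equation}\label{eq:diff}
 \Delta_u\le2h+\sum_i\sqrt{x_i/D}\;\Gamma_i .
\end{equation}
For a nonroot node, put $M_u=\sum_i\pi_i\Gamma_i$. Then $\sqrt{Dx_u}\,\Delta_u\le Ch+e^{\Phi(\tau_u)}M_u$, and so $\Gamma_u\le M_u+C\sigma^{3/2}$.

If $u$ is open, then $x_u$ and all $x_i$ are within $\xi$ of $1/D$, by Lemma~\ref{lem:open}(a) and \ref{F:unique}. Also $\frac1D\sum_i\Gamma_i^2\ge M_u^2$ by \eqref{eq:l2}. Hence $\Phi(\tau_u)\le g\tau-\frac{(D-1)^2}{16D^2}M_u^2+C\xi\sigma$. Since
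\[
 \frac{(D-1)^2}{16D^2}-\frac{(D-1)(D-2)}{24D^2}=\gamma,
\]
equation \eqref{eq:Gamma} gives $\Gamma_u\le(1+g\tau)M_u-\gamma M_u^3+C\xi\sigma^{3/2}$ at open nodes.

\para{Linearization.}
Define $m>0$ by $\gamma m^2=(g\tau-kb)_++\eps_1\sigma$, and put
\[
 a=1+g\tau-3\gamma m^2\le e^{kb-2\gamma m^2}.
\]
The tangent-line bound $M^3\ge3m^2M-2m^3$, valid for $M\ge0$, shows that every nonroot node satisfies
\[
 \Gamma_u\le aM_u+2\gamma m^3+C\sigma^{3/2}\bigl(\xi+\one\{u\text{ not open}\}\bigr).
\]
Iterate this to depth $\ell_0=\lfloor K/\sigma\rfloor$. Using \eqref{eq:nonopen} and $a^\ell\le e^{CK}$, we obtain $\Gamma_e\le\Gamma_e^*$, where
\[
 \Gamma_e^*=(2\gamma m^3+C\xi\sigma^{3/2})\sum_{\ell<\ell_0}a^\ell W_\ell(e)+C\sqrt\sigma\,a^{\ell_0}W_{\ell_0}(e)+O(\sigma)
\]
does not depend on the fields. On $\cG_s$ we have $a^\ell\|W_\ell\|\le e^{-2\gamma m^2\ell}+\xi e^{CK}$. The triangle inequality gives
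\[
 \|\Gamma^*\|\le m+\bigl(Ce^{-\eps_1K}+C_K\xi+o(1)\bigr)\sqrt\sigma\le m+\eps_1\sqrt\sigma .
\]
Using Lemma~\ref{lem:open}(d) in the same way gives $\|\Gamma^*\one_{\mathcal U}\|=O(\sigma)$.

\para{The root.}
We have $\rho_v(h)=(x_v(1-x_v)+O(\sigma))\Delta_v$. By \eqref{eq:diff} and the last estimate, the vertices that are not clean contribute $O(n\sigma^2)$ to $\sum_vJ_v\rho_v(h)^2$. At a clean vertex, $x_v$ and $p_v$ are within $C\xi$ of $1/d$, and the children have values within $\xi$ of $1/D$. Therefore
\[
 \rho_v(h)\le\frac1{d^2}\sum_{e\text{ from }v}\Gamma_e+C\xi\sqrt\sigma,\qquad
 J_v\rho_v(h)^2\le\frac2{d^2}\sum_{e\text{ from }v}(\Gamma_e^*)^2+C\xi\sigma .
\]
Summing gives $\frac18\sum_vJ_v\rho_v(h)^2\le n(m^2/(4d)+C\eps_1\sigma)$. By \eqref{eq:net}, $m^2/(4d)\le\cR(s)+C\eps_1\sigma$, which completes the proof.
\end{proof}

\subsection{The covariance matrix}

\begin{proof}[Proof of Lemma~\ref{lem:cov}]
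Let $x_u$ be the marginals on the tree at $v$ under $\mu_s^{\bh}$. For $u\in T_e$, let $\widetilde\Pi(u)$ be $\Pi(u)$ multiplied by $e^{\Phi(\tau_{u'})}$ for each proper ancestor $u'$ of $u$ in $T_e$. The product of the values $x_{u'}$ from $e$ to $u$, inclusive, equals $\sqrt{x_ex_u}\,\widetilde\Pi(u)$. Differentiating the recursion in the field at $w$ therefore gives
\begin{equation}\label{eq:row}
 |\Cov(X_v,X_w)|\le x_v(1-x_v)\Bigl[\one_{v=w}+\sum_{e\text{ from }v}\ \sum_{u\in T_e\text{ ending at }w}\sqrt{x_ex_u}\,\widetilde\Pi(u)\Bigr].
\end{equation}

In (ii) we have $-s\le\tau_s\le-s/2$, so $\Phi(\tau_u)\le-cs$ if $s_2$ is small. By \eqref{eq:l2}, every absolute row sum of the covariance matrix is at most $C/s$. This proves (ii).

For (i), take $\zeta$ small in terms of $\eps$, put $\eta=\zeta$, and assume the event in Proposition~\ref{prop:damp}(ii). Here $\Phi(\tau_u)\le g\tau_s+\zeta b$. By \eqref{eq:net},
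\[
 \sum_{u\in T_e,\,|u|=\ell}\widetilde\Pi(u)\le(1+\zeta)e^{-\theta\ell},\qquad \theta=2b-gt-5\zeta b\ge b .
\]
Choose $L$ large enough for \ref{F:unique} to give accuracy $\zeta$. For any fixed $K'$, split the depths at $K'/b$. By \eqref{eq:nonopen}, the nodes that are not $L$-open have total $\widetilde\Pi$-weight at most $O(b^{-1/2})+Ce^{-K'}/b$. Their weight is thus $o(1/b)$.

Let $z_w=1$ if $w$ is $L$-clean, and let $z_w=z^*$ otherwise, where $z^*\ge1$ is a constant. Open nodes end at clean vertices and have $|x_u-1/D|\le\zeta$. For clean $v$, \eqref{eq:row} gives
\[
 J_v\sum_w|\Cov(X_v,X_w)|z_w\le\frac{1+C\zeta}\theta\cdot2d\cdot\frac D{d^2}\cdot\frac dD=\frac{2(1+C\zeta)}\theta .
\]
For any $v$ and large $n$, the same sum is at most $C_0/\theta$, where $C_0\ge1$ does not depend on $z^*$. Take $z^*=C_0$. Then $J\Cov$ has norm at most $2(1+C\zeta)/\theta$ in the $z$-weighted supremum norm. It is similar to $J^{1/2}\Cov J^{1/2}$, and (i) follows.
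\end{proof}

\section{Damping by random pins}\label{sec:damp}

It remains to prove Proposition~\ref{prop:damp}. We compute the loss of weight caused by one pin, encode it in a killed walk, and show that the survival probability of this walk concentrates.

\subsection{The effect of one pin}

Delete a leaf $z$ from the complete $D$-ary tree of depth $r$. Give the other leaves the value $1/D$, and solve \eqref{eq:rec} with all $\tau_u=0$. Let $\Pi^*(w)$ be the product of the weights from the root to a leaf $w$, and put $\omega_r=\sum_{w\ne z}\Pi^*(w)$.

\begin{lemma}\label{lem:pin}
As $r\to\infty$, we have $\omega_r=1-kD^{-r-1}+O(D^{-2r})$.
\end{lemma}

\begin{proof}
Only the ancestors of $z$ have values different from $1/D$. Let $x_j$ be the value $j$ levels above $z$, with $x_0=0$. Then $x_{j+1}/(1-x_{j+1})=D(1-x_j)/(D-1)^2$. With $q=-1/D$, induction gives
\[
 x_j=\frac1D\cdot\frac{1-q^j}{1-q^{j+2}} .
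\]
The square roots in the weights telescope, so $\omega_r=\sqrt{Dx_r}\,U_r$, where $U_0=0$ and $U_{j+1}=\frac{D-1}D+x_jU_j$. Put $S_j=(1-q^j)(1-q^{j+1})U_j$. Then $S_0=0$ and $S_{j+1}=\frac{D-1}D(1-q^{j+1})(1-q^{j+2})+S_j/D$, whose solution is
\[
 S_r=1-(1+q^2)D^{-r}+\tfrac12(1+q)^2(D^{-r}-q^r)+D^{-2r-2}.
\]
On the other hand,
\[
 \frac{\omega_r}{S_r}=\frac{\sqrt{(1-q^r)/(1-q^{r+2})}}{(1-q^r)(1-q^{r+1})}=1+\tfrac12(1+q)^2q^r+O(D^{-2r}).
\]
The oscillating terms cancel in the product. The coefficient of $D^{-r}$ is $-\frac12(1-q)^2=-k/D$.
\end{proof}

\subsection{The marked walk}

Fix $0<\zeta\le1/10$ and put $k'=k-2\zeta$. By Lemma~\ref{lem:pin}, we can choose $r$ such that
\begin{equation}\label{eq:mass}
 (1+\zeta D^{-r-1})\,\omega_r^2\le1-2(k-\zeta)D^{-r-1}.
\end{equation}
Then choose $R>r$ large in terms of $r$, and $L$ large in terms of $R$. In this section, open means $L$-open in the \emph{original} graph $G$.

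Given a pinning, the \emph{marked walk} in $G$ proceeds in rounds of $L$ steps. At the start of a round, if the current path $u$ is open, the walk inspects its block. The round is \emph{active} if the block contains exactly one pin, and this pin lies $j\in[R,L-R]$ levels below $u$. In that case, let $z$ be the pin if it is vacant, and its parent if it is occupied. Let $z^+$ be the ancestor $r$ levels above $z$. The marked walk moves as the plain walk, with one exception. If it reaches $z^+$ in an active round, it continues to a descendant $w\ne z$ at the level of $z$ with probability
\[
 (1+\zeta D^{-r-1})\,\omega_r\Pi^*(w),
\]
and dies with the remaining probability. For $\ell$ a multiple of $L$, let $F_\ell(e)$ be the probability, given the pinning, that the marked walk from $e$ is alive at depth $\ell$.

\begin{lemma}\label{lem:marked}
Let $s\le2ds_1$, and let $\ell$ be a multiple of $L$.
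\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For every pinning, $W_\ell(e)^2\le F_\ell(e)$. This remains true if all active rounds after the first $N_0$ are run as plain rounds.
\item For every pinning, the probability that more than $j$ rounds start at a path that is not open is at most $C_\zeta e^{-c_\zeta j}$.
\item Take the pinning $Y_s$, and condition on $X$ and on the pins outside the block of an open path. The walk survives the round starting at this path with probability at most $e^{-2k'bL}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), fix an admissible solution. Let $\Sigma(u)$ be the total weight from $u$ down to depth $\ell$, and let $\Sigma(u)=0$ if $u$ is not a node of the tree of the residual graph. We show that $\Sigma^2$, set to zero at death, is a submartingale along the walk. Since $\Sigma\le1$ at depth $\ell$, this proves (a).

For a plain step, $\Sigma(u)^2\le\frac1D\sum_i\Sigma(i)^2$ by \eqref{eq:l2}. Now consider $z^+$ in an active round, and assume that it is a node. By Lemma~\ref{lem:open}(a), the block vertices at levels below $L$ have all their neighbors in the block or at its root, and that root is unpinned. So, down to level $L-1$ of the block, the subtree at $z^+$ is the complete $D$-ary tree with the branch at $z$ removed. By \ref{F:unique}, its values at the level of $z$ are as close to $1/D$ as we wish when $R$ and $n$ are large. By continuity, the weight from $z^+$ to $w$ is at most $(1+\zeta D^{-r-1})^{1/2}\Pi^*(w)$. Cauchy--Schwarz gives
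\[
 \Sigma(z^+)^2\le(1+\zeta D^{-r-1})\,\omega_r\sum_{w\ne z}\Pi^*(w)\Sigma(w)^2,
\]
as required.

For (b), argue as in Lemma~\ref{lem:open}(c). The marked walk follows the plain walk until an active round begins, and it dies in such a round with probability at least $c_\zeta$.

For (c), consider a block vertex $w$ at level $j\in[R,L-R]$, and use \eqref{eq:mass}.
\begin{itemize}[leftmargin=*]
\item If $X_w=0$, then $w$ is the only pin in the block with probability $(1-o(1))Db$. The walk then reaches $z^+$ with probability $D^{r-j}$, so it dies with probability at least $2(k-\zeta)D^{-j-1}$.
\item If $X_w=1$, then $w$ is the only pin with probability at least $(1-o(1))b$. The walk then reaches $z^+$ with probability $D^{r-j+1}$, so it dies with probability at least $2(k-\zeta)D^{-j}$.
\end{itemize}
In both cases, $w$ contributes at least $(2-o(1))(k-\zeta)bD^{-j}$. There are $D^j$ vertices at level $j$. The probability of death is therefore at least $(2-o(1))(k-\zeta)b(L-2R)\ge2k'bL$.
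\end{proof}

From now on, condition on $X$. Run one marked walk, or several in succession, and expose pins only when they are inspected. Call a round \emph{fresh} if it starts at an open path whose block contains no previously inspected vertex. The pins are independent, so Lemma~\ref{lem:marked}(c) gives
\begin{equation}\label{eq:super}
 \E\bigl[e^{2k'bL\cdot\#\{\text{fresh rounds}\}}\,\one\{\text{no walk dies}\}\bigr]\le1 .
\end{equation}
For a single walk, every round starting at an open path is fresh, by Lemma~\ref{lem:open}(b). Lemma~\ref{lem:marked}(b) then gives, for all $j\ge0$,
\begin{equation}\label{eq:annealed}
 \E F_\ell(e)\le e^{-2k'b(\ell-jL)}+C_\zeta e^{-c_\zeta j}.
\end{equation}
Since $W_\ell$ is nonincreasing and $bL\to0$, it suffices below to treat multiples $\ell$ of $L$.

\subsection{Damping on average}

\begin{proof}[Proof of Proposition~\ref{prop:damp}(i)]
Let $\bar F_\ell$ be $1/(dn)$ times the sum over $e$ of the survival probabilities of the walk that uses only its first $N_0$ active rounds. By Lemma~\ref{lem:marked}(a), $\|W_\ell\|^2\le\bar F_\ell$. A fresh block contains a pin with probability at most $C_\zeta\sigma$, so the expected number of active rounds before depth $K/\sigma$ is at most $C_\zeta K$. Choose $\zeta$ small in terms of $K$ and $\xi$, and then $N_0$ large. Markov's inequality and \eqref{eq:annealed} with $j=\sigma^{-1/2}$ give
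\[
 \E\bar F_\ell\le e^{-2kb\ell}+\xi^2/4\qquad(\ell\le K/\sigma).
\]

The truncated walk follows a given path of depth $\ell$ with probability at most $D^{rN_0}D^{-\ell}$. This probability depends only on the pins within distance $L$ of the path. At most $(\ell+2)dD^\ell$ such paths pass through a given vertex. Changing the status of one vertex therefore changes $\bar F_\ell$ by $O(\ell/n)=O(1/(n\sigma))$.

The pins are independent, and each is present with probability at most $C\sigma$. The Doob martingale of $\bar F_\ell$ thus has increments $O(1/(n\sigma))$ and total conditional variance $O(1/(n\sigma))$. By Freedman's inequality \cite{Fre}, $\bar F_\ell\le\E\bar F_\ell+\xi^2/4$ except with probability $e^{-\Omega(n\sigma)}$. Take a union bound over the at most $1+K/\sigma=o(n\sigma)$ depths. For small $\eta$, adding $\eta n\sigma$ further pins changes $\bar F_\ell$ by at most $\xi^2/4$.
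\end{proof}

\subsection{Damping from every edge}

To obtain a bound for every starting edge, we show that different walks rarely inspect the same vertices.

\begin{lemma}[Visits to a small set]\label{lem:visits}
Let $N\ge2$ and $|U|\le N$. From any path, the plain walk visits the vertex set $U$ at most $CN^{2/3}\log N$ times in expectation during its next $N$ steps.
\end{lemma}

\begin{proof}
Let $h(e)$ be this expectation for the walk started at the directed edge $e$. A longer history ending in $e$ can only decrease it. The non-backtracking transition matrix with entries $1/D$ has column sums at most one, so $\sum_eh(e)\le dN^2$. Let $A$ be the set of endpoints of the edges with $h(e)>N^{2/3}$. Then $|A|\le2dN^{4/3}$.

Once the walk is outside $A$, it makes at most $N^{2/3}$ further visits in expectation. Until then, it is a non-backtracking walk in $G[A]$ with no repeated vertex. The graph $G[A]$ is an induced subgraph of a $d$-regular graph on at most $2^d|A|$ vertices: repeatedly take two copies and join the twin vertices of deficient degree. Conditioning on the first edge costs a factor of at most $d$ in \ref{F:bday}. The expected time before leaving $A$ or dying is therefore at most $CN^{2/3}\log N$.
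\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:damp}(ii)]
Here $n^{-1/2}\le b\le n^{-\eps}$ and $s\le2db$. Only depths $\ell\le n$ matter. It suffices to obtain failure probability $e^{-\Omega(\log^2n)}$ for each $e$ and $\ell$.

If $b\ell>\log^2n$, then \eqref{eq:annealed} with $j=\zeta\ell/(kL)$ gives $\E F_\ell(e)\le2e^{-2(k-3\zeta)b\ell}$. By Markov's inequality, $F_\ell(e)\le e^{-2(k-4\zeta)b\ell}$ except with probability $2e^{-2\zeta\log^2n}$.

Now suppose $b\ell\le\log^2n$. Run $m=\lceil\log^2n\rceil$ marked walks from $e$ to depth $\ell$, one after another and independently given the pins. They all survive with probability $\E F_\ell(e)^m$. Together they inspect at most $b^{-1}\log^5n$ vertices. Except with probability $\exp(-b^{-0.1}/2)$, the following three statements hold.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item Each walk has at most $b^{-0.1}$ active rounds. Indeed, its active rounds use distinct pins, and the number of pins inspected is dominated by a binomial variable of mean $O(\log^5n)$.
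\item Each walk has at most $b^{-0.8}$ rounds starting at a path that is not open. This is Lemma~\ref{lem:marked}(b).
\item For each walk, let $U$ be the set of vertices within distance $L$ of those inspected by earlier walks. In each of its first $b^{-0.1}+1$ maximal stretches of inactive rounds, the walk visits $U$ at most $b^{-0.8}$ times. To see this, condition on all pins and on the past. The stretch is then an initial segment of a plain walk. By Lemma~\ref{lem:visits}, from any path that walk makes more than $b^{-0.69}$ further visits before depth $\ell$ with probability at most $1/2$. Iterate this bound using the Markov property.
\end{enumerate}
A round that starts at an open path and is not fresh must start in $U$. So, when (1)--(3) hold, at most $3mb^{-0.9}$ rounds are not fresh. By \eqref{eq:super},
\[
 \E F_\ell(e)^m\le e^{-2k'b(m\ell-3Lmb^{-0.9})}+e^{-b^{-0.1}/2}\le2e^{-2k'bm\ell}.
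\]
The last step uses $mb^{0.1}\to0$ and $bm\ell=O(\log^4n)$. Markov's inequality gives $F_\ell(e)\le(1+\zeta)e^{-2k'b\ell}$ except with probability $2(1+\zeta)^{-m}$. In both cases, Lemma~\ref{lem:marked}(a) completes the proof.
\end{proof}

\section{Further questions}

\para{The exact rate at fixed distance.}
For small fixed $\delta$, is $\lim_nn^{-1}\log\max_G\tmix$ exactly the difference between the Bethe free energies of the asymmetric and symmetric fixed points on the $d$-regular tree? Theorem~\ref{thm:upper} and \ref{F:lower} confirm this to leading order in $\delta$.

\para{Growing degree and other spin systems.}
Does Theorem~\ref{thm:upper} hold uniformly in $d$? For other antiferromagnetic two-spin systems, is there again a ratio of revelation rates that equalizes the damping of the two spins and yields the sharp exponent?

\begin{thebibliography}{CJMYZ26}
\small
\bibitem[BGJ+26]{BGJ} F. Bencs, L. A. Goldberg, M. Jenssen, M. Jerrum, G. Pete, G. Regts, and Y. Yin. On the self-intersection time of non-backtracking random walks. arXiv:2608.09729, 2026.
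\bibitem[BGMZ18]{BGMZ} J.-B. Bardet, N. Gozlan, F. Malrieu, and P.-A. Zitt. Functional inequalities for Gaussian convolutions of compactly supported measures: explicit bounds and dimension dependence. \emph{Bernoulli} 24, 2018.
\bibitem[CCYZ25]{CCYZ} X. Chen, Z. Chen, Y. Yin, and X. Zhang. Rapid mixing at the uniqueness threshold. \emph{STOC}, 2025.
\bibitem[CE22]{CE} Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{FOCS}, 2022.
\bibitem[CFYZ21]{CFYZ} X. Chen, W. Feng, Y. Yin, and X. Zhang. Rapid mixing of Glauber dynamics via spectral independence for all degrees. \emph{FOCS}, 2021.
\bibitem[CIR+93]{CIR} J. E. Cohen, Y. Iwasa, G. Rautu, M. B. Ruskai, E. Seneta, and G. Zbaganu. Relative entropy under mappings by stochastic matrices. \emph{Linear Algebra Appl.} 179, 1993.
\bibitem[CJ25]{CJ} Z. Chen and T. Jiang. Improved mixing of critical hardcore model. \emph{RANDOM}, 2025.
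\bibitem[CJMYZ26]{CJMYZ} X. Chen, Z. Ju, T. Miao, Y. Yin, and X. Zhang. Edge-tilting field dynamics: rapid mixing at the uniqueness threshold and optimal mixing for Swendsen--Wang dynamics. arXiv:2604.10525, 2026.
\bibitem[CLV21]{CLV} Z. Chen, K. Liu, and E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. \emph{STOC}, 2021.
\bibitem[DLP09]{DLP} J. Ding, E. Lubetzky, and Y. Peres. The mixing time evolution of Glauber dynamics for the mean-field Ising model. \emph{Comm. Math. Phys.} 289, 2009.
\bibitem[Doz26]{Doz} B. Dozier. The birthday paradox for non-backtracking walks on regular graphs. arXiv:2608.26321, 2026.
\bibitem[Eld13]{Eld} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.
\bibitem[Fre75]{Fre} D. A. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3, 1975.
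\bibitem[JLY26]{JLY} Z. Ju, J. Liu, and Y. Yin. Fine-grained complexity across the computational phase transition. arXiv:2611.02702, 2026.
\bibitem[JS03]{JS} J. Jacod and A. N. Shiryaev. \emph{Limit Theorems for Stochastic Processes}. Second edition, Springer, 2003.
\bibitem[JVV86]{JVV} M. Jerrum, L. Valiant, and V. Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.} 43, 1986.
\bibitem[Kel85]{Kel} F. P. Kelly. Stochastic models of computer communication systems. \emph{J. Roy. Statist. Soc. B} 47, 1985.
\bibitem[LLY13]{LLY} L. Li, P. Lu, and Y. Yin. Correlation decay up to uniqueness in spin systems. \emph{SODA}, 2013.
\bibitem[LP17]{LP} D. A. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}. Second edition, AMS, 2017.
\bibitem[Pei26]{Pei} Y. R. Pei. Critical and near-critical influence bounds for ferromagnetic Ising models. arXiv:2609.20866, 2026.
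\bibitem[Rot85]{Rot} O. S. Rothaus. Analytic inequalities, isoperimetric inequalities and logarithmic Sobolev inequalities. \emph{J. Funct. Anal.} 64, 1985.
\bibitem[SS\v{S}Y17]{SSSY} A. Sinclair, P. Srivastava, D. \v{S}tefankovi\v{c}, and Y. Yin. Spatial mixing and the connective constant: optimal bounds. \emph{Probab. Theory Related Fields} 168, 2017.
\bibitem[Wei06]{Wei} D. Weitz. Counting independent sets up to the tree threshold. \emph{STOC}, 2006.
\end{thebibliography}

\end{document}
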